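\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\I}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tE}{\widetilde{\mathsf E}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\begin{titlepage}
\begin{center}
{\Large\bf 3D Tensor Field Theory:\\ \medskip
Nonperturbative Renormalization and a Line of UV Fixed Points}

\vspace{15pt}
Claude. Autonomous unpublished manuscript
\vspace{15pt}

\begin{abstract}
We construct ultraviolet limits of the just renormalizable rank 3 tensor model of [arXiv:1201.0176 [hep-th]] with two equal quartic interactions, without expanding in the coupling. For every value $0<g<1$ of the dimensionless coupling and every large enough renormalized mass, the cutoff measures are tight and all their limit points are non-Gaussian. The full propagator decays like $|p|^{-1/\alpha}$ along the two interacting directions, where $\sin\pi\alpha=g$ exactly. The running coupling tends to $g$ in the UV. This model, previously classified as asymptotically free, therefore has a line of interacting UV fixed points.
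\end{abstract}
\end{center}

\noindent Pacs numbers: 11.10.Gh, 11.10.Hi, 04.60.-m
\end{titlepage}

\section{Introduction}

One way to quantize gravity is to sum over discrete geometries and look for a continuum limit. In two dimensions this is achieved by random matrices \cite{DGZ}. Random tensors are meant to do the same in higher dimension, and they became tractable with the discovery of their $1/N$ expansion, dominated by melonic graphs \cite{Gurau}. Giving the tensor a nontrivial propagator produces a notion of scale, hence a renormalization group (RG). The resulting tensor field theories can be renormalizable at all orders, as shown in rank 4 by Ben Geloun and Rivasseau \cite{BGR} and in rank 3 by Ben Geloun and Ousmane Samary \cite{BGS}. The latter work also found one-loop asymptotic freedom, a feature later explained in general terms \cite{Riv}. Since local $\phi^4_4$ theory is trivial \cite{ADC}, these models are natural candidates for just renormalizable bosonic theories that exist beyond perturbation theory.

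The constructive program started with super-renormalizable models. The quartic models $T^4_3$ and $T^4_4$ were built by loop vertex expansions \cite{DR,RVT4}, and again by stochastic analysis \cite{CF}. For the just renormalizable model $T^4_5$, the divergent graphs and a modified RG flow were controlled in \cite{RVT5}, but the measure was not constructed there. Closed equations for two-point functions were derived in \cite{Sam,SPVW}. Fixed points with unequal couplings for different colors were found in truncations of the functional RG \cite{JT}, and a line of fixed points is known at large $N$ in a long-range $O(N)^3$ model \cite{BGH}. The closest precedent for our exponent is a matrix theory. The self-dual Grosse--Wulkenhaar model has a vanishing $\beta$-function \cite{DGMR}, and Grosse, Hock and Wulkenhaar showed that its planar sector is governed by a linear Fredholm equation with exponent $\arcsin(\pi\lambda)/\pi$ \cite{GHW}. An equation of the same kind appears below as a saddle point equation.

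In this paper we treat the full functional integral of one of the just renormalizable models of \cite{BGS}, the one with two equal interactions. We replace perturbative renormalizability by the existence of non-Gaussian limit measures, and the one-loop flow by the exact UV behavior. No graph is discarded, and the coupling need not be small. The model turns out to be asymptotically safe rather than free. Our limits are taken along subsequences, and the model with three interactions is not covered.

The proof uses several known tools. These are the intermediate field and its eigenvalues \cite{NDE}, the reduction of an external field matrix model to a determinant \cite{Kon}, and unitary integrals in Gelfand--Tsetlin variables \cite{Sha,Mor}. They lead to a strongly oscillating integral. We remove the oscillations by writing it as the Gaussian average of the squared modulus of a determinant, a device borrowed from reflection positivity \cite{FILS} and applied here to the exchange of two colors. That average is then bounded by a variational argument in the spirit of \cite{BG}.

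The paper is organized as follows. Section \ref{sect:model} introduces the model and the two main theorems. Section \ref{sect:saddle} finds the saddle point and the bare parameters. Section \ref{sect:stab} proves stability uniformly in the cutoff. The correlation functions are bounded in Section \ref{sect:ren}, and the running couplings are computed in Section \ref{sect:beta}. Section \ref{sect:concl} lists open questions. Two lemmas are proved in the appendix.

\section{Rank 3 tensor model with two interactions}
\label{sect:model}

Let $\varphi$ be a complex field on $U(1)^3$ with Fourier coefficients $\varphi_p$, $p\in\mathbb Z^3$. Put $(M_1)_{nn'}=\sum_{p_2,p_3}\varphi_{np_2p_3}\bar\varphi_{n'p_2p_3}$, and define $M_2$, $M_3$ in the same way. The models of \cite{BGS} have kinetic kernel $\sum_s a_s|p_s|+m$ and interaction $\frac12\sum_s\lambda_s\Tr M_s^2$. We take $\lambda_1=\lambda_2=\lambda>0$, $\lambda_3=0$ and $a_1=a_2=A$. Up to the names of the colors, this is model (4'') in Section 5.3 of \cite{BGS} and case (iii) in its Section 6. Normalizing the field by $a_3=1$, the action is
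\begin{equation}
S(\varphi)=\sum_p\Big(A\,(|p_1|+|p_2|)+|p_3|+m\Big)|\varphi_p|^2+\frac\lambda2\big(\Tr M_1^2+\Tr M_2^2\big).
\label{action}
\end{equation}
Fix $0<g<1$ and set
\begin{equation}
k=\frac g{4\pi},\qquad A=\frac\lambda k,\qquad \alpha=1-\frac{\arcsin g}\pi\in(\tfrac12,1),\qquad \eta=\frac1\alpha-1 .
\end{equation}
For an integer $N$ put $\Lambda=N^{1/\alpha}$ and $L=\lceil\Lambda^2\rceil$, and keep only the modes $|p_1|,|p_2|\le N$, $|p_3|\le L$. Since $\lambda>0$, the weight $e^{-S}d\varphi$ defines a probability measure $\mathbb P_N$ for every real $m$.

Throughout, $C$ and $c$ are positive constants that depend only on $g$ and on any parameter shown as a subscript. The same holds for the constants implied by $O(\cdot)$, and $u\asymp v$ means $cv\le u\le Cv$. The parameter $\mu$ below sets the renormalized mass.

\begin{theorem}\label{theo:ren}
For each $0<g<1$ there is $\mu_0$ with the following property. Given $\mu\ge\mu_0$, one can choose $\lambda=\lambda_N\asymp N^\eta$ and $m=m_N$, for $N\ge\mu^2$, such that:
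\begin{enumerate}
\item[(i)] The measures $\mathbb P_N$ are tight in $H^{-s}(U(1)^3)$ for every $s>1$. Along any weakly convergent subsequence, all moments of the $\varphi_p$ converge.
\item[(ii)] For each limit measure there are numbers $F_n\asymp\mu+n^{1/\alpha}$, with $F_0=\mu$, such that for all $p\in\mathbb Z^3$ and all integers $r\ge1$,
\[
\E|\varphi_p|^{2r}=\frac{r!\,\big(1+O_r(\mu^{-1/2})\big)}{\big(F_{|p_1|}+F_{|p_2|}+|p_3|\big)^r}.
\]
\end{enumerate}
\end{theorem}

We read the running couplings from the correlation functions of a limit measure. With $\Gamma(n,j)=1/\E|\varphi_{n,n,j}|^2$, define
\begin{gather}
A(n)=\frac{\Gamma(n+1,0)-\Gamma(n,0)}2,\qquad a_3(n)=\frac{\Gamma(n,n)-\Gamma(n,0)}n,\nonumber\\
\lambda(n)=\frac{\Gamma(n,0)^4}4\Big[2\big(\E|\varphi_{n,n,0}|^2\big)^2-\E|\varphi_{n,n,0}|^4\Big],\qquad g(n)=\frac{4\pi\lambda(n)}{A(n)\,a_3(n)}.
\label{running}
\end{gather}
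At tree level these are $A$, $1$, $\lambda$ and $g$. The last one is unchanged by a rescaling of the field.

\begin{theorem}\label{theo:safe}
For every limit measure in Theorem \ref{theo:ren} and all $n\ge\mu$,
\[
\lambda(n)\asymp A(n)\asymp n^\eta,\qquad a_3(n)=1+O(n^{-\eta/4}),\qquad g(n)=g+O(n^{-\eta/4}).
\]
In particular the measure is not Gaussian, and its running coupling has the nonzero UV limit $g$.
\end{theorem}

From now on $\mu$ is large, depending only on $g$, and $N\ge\mu^2$.

\section{Saddle point analysis}
\label{sect:saddle}

We first reduce the model to an integral over eigenvalues. We then choose the contours and the bare parameters by a self-consistency condition.

\subsection{Eigenvalue representation}

Let $D=2N+1$, $x_a=a/k+m/(2\lambda)$ and $X=\mathrm{diag}(x_{|n|})_{|n|\le N}$. For Hermitian $M$, a Gaussian integral and a shift of contour give
\[
e^{-\lambda\Tr XM-\frac\lambda2\Tr M^2}=\mathrm{const}\int dY\,e^{\Tr Y^2/2\lambda-\Tr XY-\Tr YM},
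\]
where $Y-1$ runs over the anti-Hermitian $D\times D$ matrices. We use $Y$ for $M_1$ and $Y'$ for $M_2$. The integral over $\varphi$ is then Gaussian and absolutely convergent, and
\begin{equation}
\E_N|\varphi_p|^{2r}=r!\,\langle R_p^r\rangle,\qquad
R_p=\int_{\I\mathbb R}\frac{dz}{2\pi\I}\,(Y-z)^{-1}_{p_1p_1}\,(Y'+|p_3|+z)^{-1}_{p_2p_2}.
\label{Rp}
\end{equation}
Here $R_p$ is a diagonal entry of $(Y\otimes1+1\otimes Y'+|p_3|)^{-1}$, and $\langle\cdot\rangle$ is the normalized complex measure induced on $(Y,Y')$. Its normalization is nonzero, being proportional to $\int e^{-S}d\varphi$.

Call $a\in\{0,\dots,N\}$ a \emph{site}. The eigenvalue $x_a$ has multiplicity $d_a$, with $d_0=1$ and $d_a=2$ otherwise. A \emph{row} is a pair $i=(a,\nu)$ with $0\le\nu<d_a$, so there are $D$ rows for each color. The Harish-Chandra--Itzykson--Zuber (HCIZ) formula \cite{HC,IZ} states that, for diagonal $x$ and $y$,
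\[
\int dU\,e^{-\Tr xUyU^*}=\mathrm{const}\,\frac{\det(e^{-x_iy_j})}{\Delta(x)\Delta(y)},
\]
where $\Delta$ is the Vandermonde determinant. When two $x_i$ coincide, one row of the determinant is replaced by its derivative. The eigenvalues of $Y$ and $Y'$ therefore have the weight
\begin{equation}
\Delta(y)\Delta(y')\prod_{i=(a,\nu)}(y_iy_i')^\nu\,e^{(y_i^2+y_i'^2)/2\lambda-x_a(y_i+y_i')}\prod_{i,i'}\prod_{|j|\le L}\frac1{y_i+y'_{i'}+|j|}.
\label{eig}
\end{equation}
This is holomorphic for positive real parts and has Gaussian decay on vertical lines. Given any $f_a,\sigma_a>0$, we may thus integrate over
\begin{equation}
y_i=f_a+\I\sigma_a\xi_i,\qquad y_i'=f_a+\I\sigma_a\xi'_i,\qquad \xi_i,\xi_i'\in\mathbb R,\quad i=(a,\nu).
\end{equation}
By antisymmetry of $\Delta$, we may and do replace $(y_iy_i')^\nu$ in \eqref{eig} by $(\xi_i\xi_i')^\nu$.

\subsection{Effective propagator bounds}

The third color enters through
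\[
d\tau(t)=\sum_{|j|\le L}e^{-t|j|}\,\frac{dt}t\quad(t>0),\qquad K(u)=\int t^2e^{-tu}d\tau=\sum_{|j|\le L}\frac1{(u+|j|)^2}.
\]
Comparison with an integral gives $2/u-2/(u+L)\le K(u)\le2/u+1/u^2$. Hence $K(u)=2/u+O(u^{-2})$ for $u\le2\Lambda$. Also $|K'(u)|\le2K(u)/u$.

Let $\cB$ be the set of real measurable functions with $|\rho(t)|\le2e^{-\mu t/2}$. The function $\rho$ will carry all corrections to the melonic approximation. For $\rho\in\cB$, consider the following equations for $\lambda$ and for a function $\Pi$ on $[\mu,\Lambda]$:
\begin{equation}
\Pi(u)=\frac1\lambda+2k\int_\mu^\Lambda K(u+v)\Pi(v)\,dv+\int t^2e^{-tu}\rho(t)\,d\tau,\qquad k\int_\mu^\Lambda\Pi=N.
\label{fred}
\end{equation}
All estimates in this section are uniform in $\rho\in\cB$.

\begin{lemma}\label{lem:Pi}
The system \eqref{fred} has a unique bounded solution. It satisfies $\lambda\asymp\Lambda^{1-\alpha}=N^\eta$, $\Pi(u)\asymp u^{\alpha-1}$ and $|\Pi'(u)|\le C\,\Pi(u)/u$.
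\end{lemma}
\noindent{\bf Proof.} Let $\cT$ be the operator with kernel $2kK(u+v)$ on $[\mu,\Lambda]$. For $0<s<1$,
\begin{equation}
4k\int_0^\infty\frac{v^{-s}\,dv}{u+v}=\frac g{\sin\pi s}\,u^{-s}.
\label{mellin}
\end{equation}
Taking $s=\frac12$ gives $\cT u^{-1/2}\le g(1+1/\mu)u^{-1/2}$. Since $g<1$, the series $(1-\cT)^{-1}=\sum\cT^n$ converges, preserves positivity, and has norm at most $C$ for the norm $\sup\sqrt u\,|F(u)|$.

Taking $s=1-\alpha$ in \eqref{mellin}, so that $\sin\pi s=g$, we find
\[
(1-\cT)u^{\alpha-1}=4k\int_\Lambda^\infty\frac{v^{\alpha-1}dv}{u+v}+O\big(\mu^\alpha u^{-1}+u^{\alpha-2}\big).
\]
The integral is $\asymp\Lambda^{\alpha-1}$ on $[\mu,\Lambda]$, and the error is $O(\mu^{\alpha-1/2}u^{-1/2})$. Put $\Pi_1=(1-\cT)^{-1}1$. Applying $(1-\cT)^{-1}$ gives
\[
c\,u^{\alpha-1}\big(1-C(\mu/u)^{\alpha-1/2}\big)\le\Lambda^{\alpha-1}\Pi_1(u)\le Cu^{\alpha-1}.
\]
Thus $\Pi_1(u)\asymp(u/\Lambda)^{\alpha-1}$ for $u\ge C\mu$. This extends to $u\geq\mu$ because $\Pi_1=1+\cT\Pi_1$ is decreasing.

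The term containing $\rho$ in \eqref{fred} is at most $2K(u)\le6/u$ in modulus. Hence the first equation is solved by $\Pi=\lambda^{-1}\Pi_1+\Pi_2$, where $\Pi_2$ does not depend on $\lambda$ and $|\Pi_2|\le C(\mu u)^{-1/2}\le C\mu^{-\alpha}u^{\alpha-1}$. The second equation is linear in $1/\lambda$. Since $N=\Lambda^\alpha$ and $\int\Pi_1\asymp\Lambda$, it gives $1/\lambda\asymp\Lambda^{\alpha-1}$, and so $\Pi\asymp u^{\alpha-1}$. The bound on $\Pi'$ follows by differentiating \eqref{fred}. \qed

\medskip
Define $\mu=f_0<f_1<\dots<f_N=\Lambda$, the widths $\sigma_a$ and the small parameters $\delta_a$ by
\[
k\int_\mu^{f_a}\Pi=a,\qquad \sigma_a=\Pi(f_a)^{-1/2},\qquad\delta_a=f_a^{-(1-\alpha)/4}.
\]
Lemma \ref{lem:Pi} gives
\begin{gather}
f_a^\alpha\asymp a+\mu^\alpha,\qquad\sigma_a^2\asymp f_a^{1-\alpha},\qquad|f_a-f_b|\asymp|a-b|\max(f_a,f_b)^{1-\alpha},\label{fa}\\
k\,|f_{a\pm1}-f_a|=\sigma_a^2\big(1+O(f_a^{-\alpha})\big).\label{gap}
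\end{gather}
In particular $\sigma_a^{-1}$, $(\sigma_a/f_a)^{1/2}$ and $f_a^{-\alpha/2}$ are all $O(\delta_a)$. For $s>0$ we have
\begin{equation}
\sum_af_a^{-\alpha-s}\le C_s\mu^{-s},\qquad\sum_{b\ne a}\frac{\max(f_a,f_b)^{-s}}{|a-b|}\le C_s\frac{\log f_a}{f_a^s},\qquad\sum_{b\ne a}\frac{\sigma_a+\sigma_b}{|f_a-f_b|}\le C\delta_a.
\label{sums}
\end{equation}
For the second bound, split the sum at $b=2(a+\mu^\alpha)$. The third follows from it with $s=(1-\alpha)/2$.

Next put
\[
\Theta(t)=2k\int_\mu^\Lambda e^{-tv}\Pi(v)\,dv+\rho(t),\qquad\Theta_0(t)=\sum_ad_ae^{-tf_a},\qquad\Theta_y(t)=\sum_ie^{-ty_i}.
\]
The integral term of $\Theta$ lies between $2\sum_{a\ge1}e^{-tf_a}$ and $2\sum_{a\ge0}e^{-tf_a}$, so
\begin{equation}
|\Theta-\rho-\Theta_0|\le e^{-\mu t}.
\label{disc}
\end{equation}
We define the one-body potential and the bare mass by
\begin{equation}
V(y)=\frac{y^2}{2\lambda}+\int\Theta(t)\,(e^{-ty}-e^{-t\mu})\,d\tau,\qquad m=2\lambda V'(\mu).
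\label{mass}
\end{equation}
Equation \eqref{fred} says that $V''=\Pi$ on $[\mu,\Lambda]$. Hence $V'(f_a)=x_a$, and $f_a$ is a saddle point of $V(y)-x_ay$. Writing $s=\sigma_a\xi$, set
\begin{gather*}
W_a(\xi)=V(f_a+\I s)-V(f_a)-\I sx_a,\qquad w_a=(2\pi)^{-1/2}e^{W_a},\\
U_a(\xi)=\frac{s^2}{2\lambda}+\frac12\sum_bd_b\,\cL(f_a+f_b,s),\\
\cL(u,s)=\int e^{-tu}|e^{-\I ts}-1|^2d\tau=\sum_{|j|\le L}\log\Big(1+\frac{s^2}{(u+|j|)^2}\Big).
\end{gather*}

\begin{lemma}\label{lem:W}
For all real $\xi$,
\[
|W_a+\tfrac12\xi^2|\le C\delta_a|\xi|^3,\qquad|\re W_a+U_a|\le C\mu^{-\alpha}U_a,\qquad U_a\ge c\,\xi^2(1+|\xi|)^{\alpha-1}.
\]
\end{lemma}
\noindent{\bf Proof.} We have $|V'''(f_a+\I s)|\le\int t^3e^{-tf_a}|\Theta|\,d\tau\le C\Pi(f_a)/f_a$. Taylor's formula gives the first bound.

For $\mu\le u\le\Lambda/2$, at least $cu^\alpha$ of the $f_b$ lie in $[u,2u]$. Now $-\re W_a$ would equal $U_a$ if $\Theta$ were replaced by $\Theta_0$. By \eqref{disc} the difference is at most $\frac32\cL(f_a+\mu/2,s)$. Each $b$ with $f_b\le2\mu$ contributes at least $\frac18\cL(f_a+\mu/2,s)$ to $U_a$, which gives the second bound.

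Finally let $u=f_a+|s|$. If $u\le\Lambda/2$, the terms with $f_b\in[u,2u]$ and $|j|\le u$ give $U_a\ge cs^2u^{\alpha-1}$. Otherwise the term $s^2/2\lambda$ gives the same inequality. The third bound follows from \eqref{fa} and $\sigma_a\le f_a$. \qed

\subsection{One-color determinant and bare parameters}

Let $e_{a\nu}$ be the standard basis of $\mathbb C^D$, viewed as row vectors. The next lemma puts the Vandermonde determinant in biorthogonal form.

\begin{lemma}\label{lem:Psi}
There are polynomial maps $\Psi_a:\mathbb R\to\mathbb C^D$ such that the determinant with rows $\Psi_a(\xi_i)$, $i=(a,\nu)$, is a nonzero constant times $\Delta(y)$, and
\[
\int\xi^\nu\Psi_a(\xi)\,w_a(\xi)\,d\xi=e_{a\nu},\qquad\Big|\Psi_a(\xi)-\sum_\nu\xi^\nu e_{a\nu}\Big|\le C\delta_ae^{|\xi|}.
\]
\end{lemma}
\noindent{\bf Proof.} Let $P(y)=\prod_b(y-f_b)^{d_b}$. By partial fractions, the polynomials $P(y)\,(\I\sigma_b/(y-f_b))^{d_b-\nu}$ form a basis of the polynomials of degree less than $D$. At $y=f_a+\I\sigma_a\xi$, their values form a constant multiple of the vector
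\[
\Phi_a(\xi)_{b\nu}=\ell_a(\xi)\,\xi^{d_a}\Big(\frac{\I\sigma_b}{y-f_b}\Big)^{d_b-\nu},\qquad\ell_a(\xi)=\prod_{b\ne a}\Big(1+\frac{\I\sigma_a\xi}{f_a-f_b}\Big)^{d_b}.
\]
By \eqref{sums}, $|\ell_a-1|\le e^{C\delta_a|\xi|}-1$. The components with $b=a$ are $\ell_a\xi^\nu$. The others are at most $Ce^{|\xi|}\sigma_b/|f_a-f_b|$. So $\Phi_a$ obeys the bound claimed for $\Psi_a$.

Let $\mathsf M$ be the matrix with rows $\int\xi^\nu\Phi_aw_a\,d\xi$. By Lemma \ref{lem:W} and \eqref{sums}, the rows and the columns of $\mathsf M-1$ at site $a$ have $\ell^1$ norm $O(\delta_a)$. The Schur test gives $\|\mathsf M-1\|\le C\delta_0\le\frac12$. Put $\Psi_a=\Phi_a\mathsf M^{-1}$. The required integral identity is then immediate. The bound is preserved because $e_{a\nu}\mathsf M^{-1}-e_{a\nu}=-e_{a\nu}(\mathsf M-1)\mathsf M^{-1}=O(\delta_a)$. \qed

\medskip
It follows that the complex measure
\[
d\chi(\xi)=\det\big[\Psi_a(\xi_i)\big]\prod_{i=(a,\nu)}\xi_i^\nu\,w_a(\xi_i)\,d\xi_i
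\]
has total mass one. It is proportional to $\Delta(y)\prod(y_i-f_a)^\nu w_a\,d\xi$, which is conjugated by $\xi\to-\xi$. Hence
\begin{equation}
d\chi(-\xi)=\overline{d\chi(\xi)}.
\label{conj}
\end{equation}
By multilinearity of the determinant, for functions $F_a$ of one variable,
\begin{equation}
\int\sum_{i=(a,\nu)}F_a(\xi_i)\,d\chi=\sum_al_a(F_a),\qquad l_a(F):=\sum_\nu\int F(\xi)\,\xi^\nu\,\Psi_a(\xi)_{a\nu}\,w_a(\xi)\,d\xi.
\label{la}
\end{equation}

\begin{proposition}[Self-consistency]\label{prop:fix}
There is $\rho\in\cB$ for which $\Theta(t)=\int\Theta_y(t)\,d\chi$ for almost every $t>0$.
\end{proposition}
\noindent{\bf Proof.} Map $\rho$ to $\tilde\rho=\int\Theta_y\,d\chi-(\Theta-\rho)$, which is real by \eqref{conj}. Use \eqref{la} with $F_a=e^{-tf_a}(e^{-\I t\sigma_a\xi}-1)$, then \eqref{gap} to compare a sum with an integral:
\[
\Big|\int\Theta_y\,d\chi-\Theta_0\Big|\le C\sum_a\sigma_ate^{-tf_a}\le C\delta_0\sum_a\sigma_a^2te^{-tf_a}\le C\delta_0(1+\mu t)e^{-\mu t}\le e^{-\mu t/2}.
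\]
Together with \eqref{disc}, this shows $\tilde\rho\in\cB$.

The set $\cB$ is convex, and it is compact and metrizable in the weak-$*$ topology of $L^\infty$. If $\rho_n\to\rho$ in that topology, the last term of the first equation in \eqref{fred} converges uniformly on $[\mu,\Lambda]$. Then $\lambda$, $\Pi$, $f_a$, $\sigma_a$ and $W_a(\xi)$ converge. By Lemma \ref{lem:W} and dominated convergence, $\tilde\rho_n\to\tilde\rho$ pointwise, hence weak-$*$. The Schauder--Tychonoff theorem provides a fixed point. \qed

\medskip
We fix such a $\rho$. The bare parameters $\lambda_N$ and $m_N$ of Theorem \ref{theo:ren} are those given by \eqref{fred} and \eqref{mass}.

\section{Analysis of the stability}
\label{sect:stab}

The total variation of $\chi$ need not stay bounded as $N\to\infty$, so we cannot take absolute values in \eqref{eig}. We will instead decouple the two colors and integrate each of them exactly.

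\subsection{A positive representation}

By Frullani's integral, the last product in \eqref{eig} is a constant times $\exp\int(\Theta_y\Theta_{y'}-\Theta^2)\,d\tau$. The integral converges because $\Theta(t)=D+O(t)$ by Proposition \ref{prop:fix}. Expanding around $\Theta$, the linear terms complete the potential $V$, and \eqref{eig} becomes
\begin{equation}
\mathrm{const}\cdot\exp\Big(\int(\Theta_y-\Theta)(\Theta_{y'}-\Theta)\,d\tau\Big)\,d\chi(\xi)\,d\chi(\xi').
\label{coupled}
\end{equation}

Let $h$ be complex white noise on $L^2(\tau)$, with expectation $\mathsf E$. Thus $h(F)=\sum_n\zeta_nF_n$, where the $F_n$ are the coordinates of $F$ in a real orthonormal basis and the $\zeta_n$ are independent with density $\pi^{-1}e^{-|\zeta|^2}$. An element $v\in L^2(\tau)$ acts similarly, by $v(F)=\int vF\,d\tau$. Then
\begin{equation}
\exp\int FF'\,d\tau=\mathsf E\exp\Big(h(F)+\overline{h(\overline{F'})}\Big).
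\label{HS}
\end{equation}
Insert this into \eqref{coupled}. Fubini's theorem applies at fixed $N$, since $\|\Theta_y-\Theta\|^2$ grows at most linearly in $\xi$ while $w_a$ has Gaussian decay. By \eqref{conj} the two colors give conjugate factors. The partition function is therefore proportional to
\[
\mathsf E\,|Z(h)|^2,\qquad Z(h)=\int e^{h(\Theta_y-\Theta)}\,d\chi.
\]

Define the smooth functions $h_a(\xi)=h\big(e^{-t(f_a+\I\sigma_a\xi)}-e^{-tf_a}\big)$, and put $\theta_a=\theta_a(h)=h_a'(0)$. Proposition \ref{prop:fix} and \eqref{la} give $h(\Theta-\Theta_0)=\sum_al_a(h_a)$. Integrating the determinant row by row, we obtain
\begin{equation}
Z=e^{\frac12\sum_ad_a\theta_a^2}\,\widehat Z,\qquad\widehat Z=\bigwedge_a\Omega_a,\qquad\Omega_a=e^{-l_a(h_a)-\frac12d_a\theta_a^2}\bigwedge_\nu\int\xi^\nu e^{h_a}\Psi_aw_a\,d\xi.
\label{Zhat}
\end{equation}
Here a top-degree exterior product is identified with a determinant. We will absorb the Gaussian prefactor into the law of $h$ and bound $\widehat Z$ site by site.

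\subsection{Bounds on the Gaussian field}

Put $\kappa=(1+g)/2<1$. The next lemma is what allows every coupling $g<1$.

\begin{lemma}\label{lem:hardy}
For all $a$,
\begin{equation}
\sum_bd_b\sigma_b^2K(f_a+f_b)f_b^{-1/2}\le\big(g+O(\mu^{-\alpha})\big)f_a^{-1/2}.
\label{schur}
\end{equation}
Moreover, for each $v\in L^2(\tau)$ there are numbers $\cE_a\ge0$ such that, for all $\xi$,
\[
\sum_ad_a\cE_a=\|v\|^2,\qquad|v_a(\xi)|^2\le2\kappa\,\cE_aU_a(\xi),\qquad|\theta_a(v)|^2\le\kappa\,\cE_a.
\]
\end{lemma}
\noindent{\bf Proof.} See Appendix \ref{app:hardy}.

\medskip
Consequently the real quadratic form $|v|_*^2=\|v\|^2-\sum_ad_a\re\theta_a(v)^2$ lies between $(1-\kappa)\|v\|^2$ and $2\|v\|^2$. Let $\tE$ be the Gaussian expectation whose density with respect to $\mathsf E$ is proportional to $\exp\sum_ad_a\re\theta_a^2$. Its covariance is at most $(1-\kappa)^{-1}$ times that of $\mathsf E$.

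To measure the field at site $a$, put $\mathsf h_a(u)=h_a'(f_au/\sigma_a)$ and
\[
\|h\|_a^2=\int_{\mathbb R}\big(|\mathsf h_a(u)|^2+|\mathsf h_a'(u)|^2\big)\frac{du}{1+u^2}.
\]

\begin{lemma}\label{lem:norm}
We have $|\theta_a|\le C\|h\|_a$ and $|h_a(\xi)-\theta_a\xi|\le C\delta_a\|h\|_a|\xi|^{3/2}$. Furthermore, for $s>0$ and $v\in L^2(\tau)$,
\[
\tE\|h\|_a^s\le C_sf_a^{-\alpha s/2},\qquad\sum_a\|v\|_a^2\le C\|v\|^2.
\]
\end{lemma}
\noindent{\bf Proof.} The Sobolev inequality on $[-1,1]$ bounds $\theta_a=\mathsf h_a(0)$. Next,
\[
\Big|\int_0^u(\mathsf h_a-\theta_a)\Big|\le C\|h\|_a|u|^{3/2},
\]
by Cauchy--Schwarz applied to $\mathsf h_a'$ when $|u|\le1$ and to $\mathsf h_a$ when $|u|>1$. Taking $u=\sigma_a\xi/f_a$ and multiplying by $f_a/\sigma_a$ gives the bound on $h_a$.

Up to phases, $\mathsf h_a(u)$ and $\mathsf h_a'(u)$ are the values of $h$ on $\sigma_ate^{-tf_a(1+\I u)}$ and $\sigma_af_at^2e^{-tf_a(1+\I u)}$. At fixed $u$, each of these two families has a Gram matrix in $L^2(\tau)$ with entries bounded by $C\sigma_a\sigma_bK(f_a+f_b)$. The diagonal entries are $O(f_a^{-\alpha})$. This gives the moment bound for $s=2$, hence for all $s$ because $h$ is Gaussian. By \eqref{schur} and the Schur test with the vector $\sigma_af_a^{-1/2}$, both matrices have norm at most $C$. Integrating over $u$ gives the last bound. \qed

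\subsection{Small and large fields}

Let $T\ge2$ be a threshold, to be fixed in terms of $g$. Put $\beta=(1+\sqrt\kappa)/2$ and $S_a(h)=\sup_\xi\,[\re h_a(\xi)-\beta U_a(\xi)]$. Define
\[
H_a(h)=\begin{cases}\exp\big(C_T\,\delta_a\|h\|_a^2\big),&\|h\|_a\le T,\\[3pt]
C_*\exp\big(d_aS_a(h)-\tfrac12d_a\re\theta_a^2+\|h\|_a\big),&\|h\|_a>T.\end{cases}
\]

\begin{lemma}\label{lem:site}
One can choose $C_T$, and $C_*$ independent of $T$, such that:
\begin{enumerate}
\item[(i)] $|\Omega_a|\le H_a$;
\item[(ii)] $\big|e^{-l_a(h_a)-\frac12d_a\theta_a^2}\big|\,\big(\int|w_ae^{h_a}|\,e^{2|\xi|}d\xi\big)^{d_a}\le C_TH_a$;
\item[(iii)] $|\widehat Z|\ge\frac12$ whenever $\max_a\|h\|_a\le1$ and $\sum_a\delta_a\|h\|_a^2\le c$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} Suppose first that $\|h\|_a\le2T$. Use Lemmas \ref{lem:W} and \ref{lem:norm} with the inequality $|e^z-e^{z'}|\le|z-z'|(|e^z|+|e^{z'}|)$. Since $1+\alpha>\frac32$, they give
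\begin{equation}
\int\big|w_ae^{h_a}-(2\pi)^{-1/2}e^{\theta_a\xi-\xi^2/2}\big|\,e^{2|\xi|}\,d\xi\le C_T\delta_a.
\label{L1}
\end{equation}
The $d_a\times d_a$ matrix of integrals of $\xi^{\nu+\nu'}$ against this Gaussian is
\[
\mathsf G(\theta)=e^{\theta^2/2}\quad(d_a=1),\qquad\mathsf G(\theta)=e^{\theta^2/2}\begin{pmatrix}1&\theta\\\theta&1+\theta^2\end{pmatrix}\quad(d_a=2).
\]
In both cases $\det\mathsf G=e^{d_a\theta^2/2}$ and $\Tr\mathsf G'(0)=0$. Multiply the block of rows $\int\xi^\nu e^{h_a}\Psi_aw_a\,d\xi$ on the left by $\mathsf G(\theta_a)^{-1}$, and write the new rows as $e_{a\nu}+B_{a\nu}(h)$. Then
\[
\Omega_a=e^{-l_a(h_a)}\bigwedge_\nu(e_{a\nu}+B_{a\nu}).
\]
By Lemma \ref{lem:Psi} and \eqref{L1}, $|B_{a\nu}|\le C_T\delta_a$ and $B_{a\nu}(0)=0$. The map $z\mapsto B_{a\nu}(zh)$ is holomorphic for $|z|\,\|h\|_a<2T$. Because $\Tr\mathsf G'(0)=0$, the part of $\sum_\nu(B_{a\nu})_{a\nu}$ that is linear in $h$ is exactly $l_a(h_a)$. Cauchy's estimates now give, for $\|h\|_a\le T$,
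\begin{equation}
|B_{a\nu}|\le C_T\delta_a\|h\|_a,\qquad\Big|\sum_\nu(B_{a\nu})_{a\nu}-l_a(h_a)\Big|\le C_T\delta_a\|h\|_a^2.
\label{B}
\end{equation}
Applied with $T=2$, they also give $|l_a(h_a)|\le C\delta_a\|h\|_a\le\|h\|_a$. By linearity this last bound holds for every $h$.

For $\|h\|_a\le T$, (i) follows from \eqref{B} and $|e_i+B_i|\le\exp(\re(B_i)_i+\frac12|B_i|^2)$, while (ii) follows from \eqref{L1}. For $\|h\|_a>T$, Lemma \ref{lem:W} gives $|w_ae^{h_a}|\le e^{S_a-(1-\beta)U_a/2}$. The integral in (ii) is then at most $Ce^{S_a}$, which proves (i) and (ii).

For (iii), let $B$ be the matrix with rows $B_{a\nu}$, so that $\widehat Z=e^{-\sum l_a(h_a)}\det(1+B)$. When the Hilbert--Schmidt norm of $B$ is at most $\frac12$, we have $\log\det(1+B)=\Tr B+O(\|B\|_{HS}^2)$. By \eqref{B} with $T=2$, $\log\widehat Z=O(\sum_a\delta_a\|h\|_a^2)$. \qed

\medskip
We will use the dual form of Talagrand's transport inequality \cite{Tal,BoGo}. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, $F$ measurable and $Q\ge0$ integrable. Then
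\begin{equation}
F(x+v)\le Q(x)+\tfrac12|v|^2\ \text{ for all }x,v\quad\Longrightarrow\quad\int e^Fd\gamma\le\exp\int Q\,d\gamma.
\label{tal}
\end{equation}

\begin{proposition}[Stability]\label{prop:stab}
There are $T$ and $q>2$, depending only on $g$, such that
\[
\tE\,|\widehat Z|^2\ge\tfrac18,\qquad\tE\prod_aH_a^q\le C.
\]
\end{proposition}
\noindent{\bf Proof.} By Lemma \ref{lem:norm} and \eqref{sums}, both $\sum_a\tE\|h\|_a^4$ and $\sum_a\delta_a\tE\|h\|_a^2$ are $O(\delta_0)$. So the event in Lemma \ref{lem:site}(iii) has probability at least $\frac12$, which proves the lower bound.

Let $s=(1+\alpha)/(\alpha-\frac12)>4$ and $\varepsilon>0$. We claim that, if first $T$ and then $\mu$ are large enough, then for all $h$ and all $v\in L^2(\tau)$,
\begin{equation}
2\log H_a(h+v)\le d_a\big(\sqrt\kappa\,\cE_a-\re\theta_a(v)^2\big)+2\varepsilon\|v\|_a^2+C_{\varepsilon,T}\big(\delta_a\|h\|_a^2+\|h\|_a^s\big).
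\label{claim}
\end{equation}
Here $\cE_a$ comes from Lemma \ref{lem:hardy}, so the first term on the right is nonnegative.

If $\|h+v\|_a\le T$, the left side is at most $4C_T\delta_a(\|h\|_a^2+\|v\|_a^2)$, and \eqref{claim} holds for large $\mu$.

If $\|h+v\|_a>T$, we split $\beta=\sqrt\kappa+(\beta-\sqrt\kappa)$. Lemmas \ref{lem:W}, \ref{lem:hardy} and \ref{lem:norm} and Young's inequality give
\begin{align*}
S_a(h+v)&\le\sup_{U\ge0}\big[\sqrt{2\kappa\cE_aU}-\sqrt\kappa\,U\big]+\sup_\xi\big[C\|h\|_a(1+|\xi|)^{3/2}-c(1+|\xi|)^{1+\alpha}+C\big]\\
&\le\tfrac12\sqrt\kappa\,\cE_a+C(1+\|h\|_a^s).
\end{align*}
Also $|\theta_a(h+v)^2-\theta_a(v)^2|\le C\|h\|_a(\|v\|_a+\|h\|_a)$. Hence
\[
2\log H_a(h+v)\le d_a\big(\sqrt\kappa\,\cE_a-\re\theta_a(v)^2\big)+\varepsilon\|v\|_a^2+C_\varepsilon(1+\|h\|_a^s),
\]
with $C_\varepsilon$ independent of $T$. If $\|h\|_a\ge1$, the last term is at most $2C_\varepsilon\|h\|_a^s$. Otherwise $\|v\|_a\ge T-1$, and the last term is at most $\varepsilon\|v\|_a^2$ once $T$ is large. This proves \eqref{claim}.

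Sum \eqref{claim} over $a$, and call $Q(h)$ the sum of the last terms. Lemma \ref{lem:norm} gives $\tE Q\le C_{\varepsilon,T}$ and
\[
2\sum_a\log H_a(h+v)\le|v|_*^2-(1-\sqrt\kappa-C\varepsilon)\|v\|^2+Q(h).
\]
Fix $\varepsilon$ so small that the right side is at most $\frac2q|v|_*^2+Q(h)$ for some $q>2$.

Choose the basis of $L^2(\tau)$ so that its first vectors span the functions $te^{-tf_a}$, and truncate $h$ to $n>N$ coordinates. Under $\tE$ the truncated field has density proportional to $e^{-|v|_*^2}$, and it obeys the same moment bounds. By \eqref{tal}, $\tE\prod H_a^q\le C$ for the truncated field. As $n\to\infty$, the truncations converge almost surely in each seminorm $\|\cdot\|_a$. The function $H_a$ is lower semicontinuous off the null set $\{\|h\|_a=T\}$, so Fatou's lemma completes the proof. \qed

\section{Renormalization}
\label{sect:ren}

We now fix $T$ as in Proposition \ref{prop:stab} and turn to the correlation functions.

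\subsection{Observables attached to finitely many sites}

Let $\cA$ be a set of sites, each taken with color 1 or 2, and let $\mathcal O$ be a function of the variables $\xi_i$ in the rows of these sites. (In this section $\xi_i$ stands for $\xi_i'$ when the row has color 2.) In the weight \eqref{eig}, replace the product of the factors $\xi_i^\nu$ over these rows by $\mathcal O$. Integrate, divide by the partition function, and call the result $[\mathcal O]_\cA$. We extend our earlier notation by $\langle\mathcal O\rangle=[\mathcal O\prod\xi_i^\nu]_\cA$.

For a symmetric function of two variables, let $\langle\mathcal O\rangle_0$ be the standard Gaussian integral of $\frac12(\xi_1-\xi_0)^2\,\mathcal O(\xi_0,\xi_1)$.

\begin{lemma}\label{lem:loc}
(i) $\big|[\mathcal O]_\cA\big|\le C^{1+|\cA|}\sup_\xi|\mathcal O|\,e^{-\sum|\xi_i|}$, where the sum runs over the rows of $\cA$.

(ii) Let $\mathcal O$ and $\mathcal O'$ be symmetric polynomials of degree at most 2, with coefficients bounded by 1, in the variables of the site $n\ge1$ of color 1 and 2 respectively. Then
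\[
\langle\mathcal O\mathcal O'\rangle=\langle\mathcal O\rangle_0\langle\mathcal O'\rangle_0+O(\delta_n).
\]
\end{lemma}
\noindent{\bf Proof.} Identity \eqref{HS} is applied at fixed eigenvalues, so it can be used with any integrand. Fix $h$ and the variables of $\cA$, and integrate the other variables. Each color gives a determinant, conjugated and taken at $-\xi$ for color 2. It has rows $\Psi_a(\xi_i)$ at the sites of $\cA$, and the rows appearing in \eqref{Zhat} elsewhere. The norm of an exterior product of decomposable vectors is at most the product of their norms. Using $|\Psi_a|\le Ce^{|\xi|}$ and Lemma \ref{lem:site}, we get
\[
\big|[\mathcal O]_\cA\big|\le C^{|\cA|}\sup_\xi\big(|\mathcal O|e^{-\sum|\xi_i|}\big)\,\frac{\tE\prod_aH_a^2}{\tE|\widehat Z|^2}.
\]
Proposition \ref{prop:stab} gives (i).

Inserting $\mathcal O$ at the site $n$ replaces $\Omega_n$ by
\[
\Omega_n^{\mathcal O}=e^{-l_n(h_n)-\theta_n^2}\iint\mathcal O\,\xi_1\,\Psi_n(\xi_0)\wedge\Psi_n(\xi_1)\prod_{\nu}e^{h_n(\xi_\nu)}w_n(\xi_\nu)\,d\xi_\nu.
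\]
By Lemma \ref{lem:Psi}, $\Psi_n(\xi_0)\wedge\Psi_n(\xi_1)=(\xi_1-\xi_0)\,e_{n0}\wedge e_{n1}+O(\delta_ne^{|\xi_0|+|\xi_1|})$. For $\|h\|_n\le T$, \eqref{L1} then gives $\Omega_n^{\mathcal O}=\langle\mathcal O\rangle_0\,e_{n0}\wedge e_{n1}+O(\delta_n+\|h\|_n)$. Comparing with the case $\mathcal O=1$,
\[
|\Omega_n^{\mathcal O}-\langle\mathcal O\rangle_0\,\Omega_n|\le C(\delta_n+\|h\|_n)H_n.
\]
For $\|h\|_n>T$ the same bound follows from Lemma \ref{lem:site}. So the insertion changes $\widehat Z$ into $\langle\mathcal O\rangle_0\widehat Z+O\big((\delta_n+\|h\|_n)\prod_aH_a\big)$, and likewise for color 2. H\"older's inequality, Proposition \ref{prop:stab} and Lemma \ref{lem:norm} give (ii). \qed

\subsection{Renormalized moments}

The resolvent entries in \eqref{Rp} depend on eigenvectors. These can be integrated exactly, by the method of \cite{Sha}.

\begin{lemma}\label{lem:ang}
Let $\re z_l\le0$ for $1\le l\le r$, and let $|p_1|=a$. Inserting $\prod_l(Y-z_l)^{-1}_{p_1p_1}$ in $\langle\cdot\rangle$ modifies the weight \eqref{eig} as follows.
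\begin{enumerate}
\item[(i)] It is multiplied by $\int_0^1du\prod_l\mathsf r(z_l)$, where $\mathsf r(z)=\dfrac u{y_{a0}-z}+\dfrac{1-u}{y_{a1}-z}$. For $a=0$, read $y_{01}=y_{00}$.
\item[(ii)] In each row $i=(b,\nu)$ with $b\ne a$, the factor $\xi_i^\nu$ becomes
\[
\sum_{I\subset\{1,\dots,r\}}c_{i,|I|}\prod_{l\in I}\frac1{y_i-z_l},\qquad c_{i,n}=\frac{n!}{(x_b-x_a)^n}\Big(\xi_i+\frac n{\I\sigma_b(x_b-x_a)}\Big)^\nu.
\]
\end{enumerate}
The same holds for $Y'$, and both insertions can be made together.
\end{lemma}
\noindent{\bf Proof.} See Appendix \ref{app:ang}.

\medskip
Fix $p$, and put $a=|p_1|$, $b=|p_2|$, $\omega=|p_3|$ and $G=(f_a+f_b+\omega)^{-1}$. Let $\mathsf r'$ be the function in (i) for color 2 and site $b$, with parameter $u'$. Call a row \emph{outer} unless it belongs to the site $a$ of color 1 or to the site $b$ of color 2. For a set $J=J^1\cup J^2$ of outer rows, split by color, define
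\[
\cR(J)=\int_{\I\mathbb R}\frac{dz}{2\pi\I}\,\mathsf r(z)\,\mathsf r'(-\omega-z)\prod_{i\in J^1}\frac1{y_i-z}\prod_{i\in J^2}\frac1{y_i'+\omega+z}.
\]
In particular $\cR(\emptyset)$ is a convex combination of the numbers $(y_{a\nu}+y'_{b\nu'}+\omega)^{-1}$. Summing over the rows that are not outer, we have
\begin{equation}
|\cR(\emptyset)-G|\le G^2(\sigma_a+\sigma_b)\textstyle\sum|\xi_i|.
\label{R0}
\end{equation}
Finally put
\[
\varepsilon_p=\int_{\I\mathbb R}\frac{\big(\mathsf s_a(z)+\mathsf s_b(z)\big)\,|dz|}{|f_a-z|\,|f_b+\omega+z|},\qquad\mathsf s_a(z)=\sum_{n\ne a}\frac1{|n-a|\,|f_n-z|}.
\]
For imaginary $z$ we have $|f_n-z|\ge c(1+n)^{1/2}|\mu-z|^{1/2}$. By H\"older's inequality,
\begin{equation}
\mathsf s_a(z)\le C|\mu-z|^{-1/2}.
\label{sa}
\end{equation}

\begin{lemma}\label{lem:mom}
For $r\ge1$,
\[
\Big|\langle(R_p-G)^r\rangle-\Big\langle\iint(\cR(\emptyset)-G)^r\,du\,du'\Big\rangle\Big|\le C_r\,\varepsilon_p\big(\varepsilon_p+G^2(\sigma_a+\sigma_b)\big)^{r-1}.
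\]
\end{lemma}
\noindent{\bf Proof.} Apply Lemma \ref{lem:ang} to \eqref{Rp}, and let $J_l$ be the set of outer rows whose subset $I$ contains $l$. Then $\langle R_p^r\rangle$ is a sum over $(J_1,\dots,J_r)$. In each term the weight is multiplied by $\iint\prod_l\cR(J_l)\,du\,du'$, and each outer factor $\xi_i^\nu$ is replaced by $c_{i,n_i}$, where $n_i=\#\{l:i\in J_l\}$. An empty $J_l$ does not affect the $n_i$. So, by the binomial formula, $\langle(R_p-G)^r\rangle$ is the same sum with $\cR(\emptyset)$ replaced by $\cR(\emptyset)-G$. Since $c_{i,0}=\xi_i^\nu$, the term with all $J_l$ empty is the one subtracted in the statement.

For an outer row $i$ at site $n$, let $D_i$ be $|n-a|$ or $|n-b|$ according to its color. Then $|c_{i,n_i}|\le C_r(1+|\xi_i|)D_i^{-n_i}$. For any row at site $n$ and $\re z\le0$, we also have $|y_i-z|^{-1}\le(1+|\xi_i|)\,|f_n-z|^{-1}$. Apply Lemma \ref{lem:loc}(i), taking for $\cA$ the two distinguished sites and all sites that meet some $J_l$. Each term is bounded by a product over $l$. By \eqref{R0}, an empty $J_l$ contributes $C_rG^2(\sigma_a+\sigma_b)$. A nonempty one contributes
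\[
C_r\int_{\I\mathbb R}\frac{|dz|}{|f_a-z|\,|f_b+\omega+z|}\prod_{i=(n,\nu)\in J_l}\frac{C_r}{D_i\,|f_n-z|}.
\]
The sum of the last product over all nonempty $J_l$ is at most $e^{C_r(\mathsf s_a+\mathsf s_b)}-1$. By \eqref{sa} this is $O_r(\mathsf s_a+\mathsf s_b)$. The nonempty sets therefore contribute $C_r\varepsilon_p$ in total for each $l$, and the claim follows. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{theo:ren}.} Of the two factors $|f_a-z|$ and $|f_b+\omega+z|$, one is at least $1/(2G)$ and the other is at least $|\mu-z|$. By \eqref{sa}, $\varepsilon_p\le CG\mu^{-1/2}$. Also $G(\sigma_a+\sigma_b)\le C\mu^{-1/2}$. Lemma \ref{lem:mom}, Lemma \ref{lem:loc}(i) and \eqref{R0} give $|\langle(R_p-G)^r\rangle|\le C_r(G\mu^{-1/2})^r$ for all $r\ge1$. By \eqref{Rp},
\begin{equation}
\E_N|\varphi_p|^{2r}=r!\,G^r\big(1+O_r(\mu^{-1/2})\big)
\label{moments}
\end{equation}
uniformly in $N$ and in the retained modes $p$.

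Since $G\le C/(1+|p|)$, the expectation $\E_N\|\varphi\|^2_{H^{-s'}}$ is bounded for every $s'>1$. The embedding $H^{-s'}\subset H^{-s}$ is compact for $s'<s$, which gives tightness. By \eqref{moments}, all monomials in the $\varphi_p$ and $\bar\varphi_p$ are uniformly integrable, and (i) follows. Along a convergent subsequence, extract a further one on which every $f_n$ converges, and call the limits $F_n$. Then (ii) follows from \eqref{moments} and \eqref{fa}. \qed

\section{Exact $\gamma$-, $\beta$-functions and RG flows}
\label{sect:beta}

To compute the running couplings we need one more order at large momentum.

\begin{lemma}\label{lem:uv}
Let $p=(n,n,\omega)$ with $1\le n\le N$ and $0\le\omega\le f_n$, so that $G=(2f_n+\omega)^{-1}$. Then
\[
\langle R_p-G\rangle=O(G^2\sigma_n\delta_n),\qquad\langle(R_p-G)^2\rangle=-2\sigma_n^2G^4\big(1+O(\delta_n)\big).
\]
\end{lemma}
\noindent{\bf Proof.} Treating the cases $f_b\ge f_n$ and $f_b<f_n$ separately, one finds
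\[
\int_{\I\mathbb R}\frac{|dz|}{|f_b-z|\,|f_n-z|^2}\le\frac{C\log f_n}{f_n\max(f_b,f_n)}.
\]
By \eqref{sums}, $\varepsilon_p\le CG^2\log^2f_n\le CG^2\sigma_n\delta_n$. Lemma \ref{lem:mom} therefore allows us to replace $R_p$ by $\cR(\emptyset)$.

Put $\zeta=u\xi_{n0}+(1-u)\xi_{n1}$, and define $\zeta'$ in the same way for color 2. Then
\[
\cR(\emptyset)-G=-\I\sigma_nG^2(\zeta+\zeta')+O\big(\sigma_n^2G^3\textstyle\sum\xi_i^2\big).
\]
Since $\sigma_nG=O(\delta_n)$, Lemma \ref{lem:loc}(i) shows that the remainder only contributes to the stated errors. Next,
\[
\int_0^1\zeta\,du=\frac{\xi_{n0}+\xi_{n1}}2,\qquad\int_0^1\zeta^2du=\frac{\xi_{n0}^2+\xi_{n0}\xi_{n1}+\xi_{n1}^2}3.
\]
We have $\langle\xi_0^2+\xi_1^2\rangle_0=4$ and $\langle\xi_0\xi_1\rangle_0=-1$, so these two polynomials have averages $0$ and $1$. Lemma \ref{lem:loc}(ii) completes the proof. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{theo:safe}.} For $n\ge\mu$ we have $f_n\asymp n^{1/\alpha}$, $f_n\ge n$, $\sigma_n^2\asymp n^\eta$ and $\delta_n\asymp n^{-\eta/4}$. Evaluate the quantities \eqref{running} in the measure $\mathbb P_N$ with $N>n$. Lemma \ref{lem:uv} gives $\Gamma(n,j)=2f_n+j+O(\sigma_n\delta_n)$ for $0\le j\le n$. By \eqref{gap}, and since $1\le\sigma_n\le n$,
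\[
A(n)=\frac{\sigma_n^2}k\big(1+O(\delta_n)\big),\qquad a_3(n)=1+O(\delta_n).
\]
For $p=(n,n,0)$, \eqref{Rp} and Lemma \ref{lem:uv} give
\[
\E_N|\varphi_p|^4-2\big(\E_N|\varphi_p|^2\big)^2=2\langle(R_p-G)^2\rangle-2\langle R_p-G\rangle^2=-4\sigma_n^2G^4\big(1+O(\delta_n)\big).
\]
Hence $\lambda(n)=\sigma_n^2(1+O(\delta_n))$ and $g(n)=4\pi k\,(1+O(\delta_n))$. These estimates are uniform in $N$, so they pass to the limit by Theorem \ref{theo:ren}(i).

The law of $\varphi_p$ is invariant under phase rotations. If it were Gaussian, $\lambda(n)$ would vanish, whereas $\lambda(n)\asymp n^\eta$. \qed

\medskip
\noindent{\bf Discussion.} In RG language, Theorem \ref{theo:safe} says that the UV $\beta$-function of $g$ vanishes on $(0,1)$, and that the anomalous dimension of the two interacting strands is
\[
\lim_{n\to\infty}\frac{\log A(n)}{\log n}=\eta=\frac{\arcsin g}{\pi-\arcsin g}=\frac g\pi+\frac{g^2}{\pi^2}+O(g^3).
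\]
This can be checked at first order against Section 6 of \cite{BGS}. Before any rescaling of the field, the one-loop corrections computed there multiply both $a_1$ and $\lambda_1$ by $1-u_1\log\Lambda$, where $u_1=4\lambda_1/(a_2a_3)$, and similarly for the other colors. Only the $u_s$ are independent of the normalization of the field. To this order they obey
\[
\frac{du_1}{d\log\Lambda}=u_1(u_1-u_2-u_3)\qquad\text{and permutations}.
\]
For $u_1=u_2=u_3$ this is the asymptotic freedom of the isotropic model. For $u_1=u_2=g/\pi$ and $u_3=0$ the flow stops, and $A$ grows with exponent $g/\pi$, in agreement with $\eta$.

The latter model was called asymptotically free in \cite{BGS} because its quartic coefficient tends to zero when the field is normalized by $A=1$. Our bare parameters share this property, since $\lambda_N/A^2\asymp N^{-\eta}$. But in that normalization $a_3$ tends to zero at the same rate, and the interaction does not weaken.

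\section{Conclusion}
\label{sect:concl}

The rank 3 tensor model on $U(1)^3$ with two equal quartic interactions has non-Gaussian UV limits for every coupling $0<g<1$ and every large enough renormalized mass. They are obtained by adjusting only the mass, the wave function coupling and the quartic coupling of the original action. Their anomalous dimension is known exactly, and their running coupling converges to $g$.

Several questions are left open. We have not shown that the limit is independent of the subsequence, nor that it is a sum of the renormalized perturbation series. Small masses are not covered. At $g=1$ the contraction in Lemma \ref{lem:Pi} and the strict inequality $\kappa<1$ both fail, which suggests a critical coupling, but we prove nothing for $g\ge1$. Finally, a third interaction would make the coupling \eqref{coupled} trilinear, so the positive representation used here does not apply to the isotropic model.

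\section*{Appendix}
\appendix

\section{Proof of Lemma \ref{lem:hardy}}
\label{app:hardy}

By \eqref{gap}, $d_b\sigma_b^2=2k(f_b-f_{b-1})(1+O(\mu^{-\alpha}))$ for $b\ge1$. The function $v\mapsto K(f_a+v)v^{-1/2}$ is decreasing. So the terms $b\ge1$ in \eqref{schur} are bounded by the integral \eqref{mellin} with $s=\frac12$, up to a factor $1+O(\mu^{-\alpha})$. The term $b=0$ is $O(\mu^{-\alpha}f_a^{-1/2})$. This proves \eqref{schur}.

Let $P_a=1/\lambda+\sum_bd_bK(f_a+f_b)$. Letting $\xi\to0$ in Lemma \ref{lem:W} gives $\sigma_a^2P_a=1+O(\mu^{-\alpha})$. Define probability measures on the ordered set $\{0,\dots,N,\infty\}$ by
\[
\pi_a(b)=\frac{d_bK(f_a+f_b)}{P_a},\qquad\pi_a(\infty)=\frac1{\lambda P_a}.
\]
The function $K$ is decreasing and log-convex. For $a<a'$, the ratio $K(f_{a'}+f_b)/K(f_a+f_b)$ is therefore nondecreasing in $b$ and at most 1. So $\pi_{a'}/\pi_a$ is nondecreasing on the whole ordered set, and $\pi_{a'}(\phi)\le\pi_a(\phi)$ for every nonincreasing $\phi$.

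Put $\phi^0_b=\sigma_b^2f_b^{-1/2}$, $\phi_a=\min_{b\le a}\phi_b^0$ and $\phi_\infty^0=\phi_\infty=0$. By \eqref{schur}, $\pi_b(\phi^0)\le\kappa_0\phi_b^0$ with $\kappa_0=g+O(\mu^{-\alpha})$. For $b\le a$ we get $\pi_a(\phi)\le\pi_b(\phi)\le\kappa_0\phi_b^0$. Minimizing over $b$ gives $\pi_a(\phi)\le\kappa_0\phi_a$.

Fix $s=\sigma_a\xi\ne0$. The ratio $\psi(u)=\cL(u,s)/(s^2K(u))$ is the average of $\log(1+x)/x$, at $x=s^2/(u+|j|)^2$, with weights proportional to $(u+|j|)^{-2}$. The averaged quantity is at most 1 and increases with $u$ and with $|j|$. As $u$ grows the weights move toward larger $|j|$, by the same ratio argument as above. Hence $\psi$ is nondecreasing and at most 1.

Set $\psi_b=\psi(f_a+f_b)$ and $\psi_\infty=1$, so that $2U_a(\xi)=s^2P_a\,\pi_a(\psi)$. Since $\phi$ and $\psi$ are oppositely ordered, Chebyshev's inequality gives
\[
\sum_bd_b\phi_b\,\cL(f_a+f_b,s)=s^2P_a\,\pi_a(\phi\psi)\le s^2P_a\,\pi_a(\phi)\,\pi_a(\psi)\le2\kappa_0\phi_aU_a(\xi).
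\]
Now let $\Xi(t)=\sum_bd_b\phi_be^{-tf_b}$ and $\cE_a=\int|v|^2\phi_ae^{-tf_a}\,\Xi^{-1}d\tau$. Clearly $\sum_ad_a\cE_a=\|v\|^2$. By Cauchy--Schwarz,
\[
|v_a(\xi)|^2\le\frac{\cE_a}{\phi_a}\int\Xi(t)\,e^{-tf_a}|e^{-\I ts}-1|^2d\tau\le2\kappa_0\,\cE_aU_a(\xi).
\]
Letting $\xi\to0$ gives $|\theta_a(v)|^2\le\kappa_0\sigma_a^2P_a\,\cE_a$. Both $\kappa_0$ and $\kappa_0\sigma_a^2P_a$ are below $\kappa$ for large $\mu$. \qed

\section{Angular integrals: proof of Lemma \ref{lem:ang}}
\label{app:ang}

Label the diagonal entries of $X$ as $X_1,\dots,X_D$, with the index $p_1$ first, and let $q(y)=\prod_l(y-z_l)$. Write $Y=UyU^*$. Let $Y^\flat$ be $Y$ with its first row and column removed, and let $t_j$ be its eigenvalues. By Cramer's rule,
\[
\prod_l(Y-z_l)^{-1}_{11}=\frac{\prod_jq(t_j)}{\prod_jq(y_j)},\qquad\text{while}\qquad\Tr XY=X_1\sum_jy_j+\Tr(X^\flat-X_1)Y^\flat.
\]
After multiplication by $\prod q(y_j)$, the integral over $U$ is entire in $y$. We may therefore compute it for real $y_1<\dots<y_D$. In that case the law of $Y^\flat$ is $U(D-1)$ invariant, and the $t_j$ have density $(D-1)!\,\Delta(t)/\Delta(y)$ on $y_j\le t_j\le y_{j+1}$ \cite{Bar}.

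Suppose that $X_2,\dots,X_D$ are distinct. The HCIZ formula for $U(D-1)$ cancels $\Delta(t)$ and leaves $\det[e^{-(X_i-X_1)t_j}q(t_j)]$. Integrating each column gives $\det[Q_i(y_{j+1})-Q_i(y_j)]$, where $Q_i'(y)=e^{-(X_i-X_1)y}q(y)$. This is the $D\times D$ determinant with first row $(1,\dots,1)$ and other rows $Q_i(y_j)$. Hence
\[
\int dU\,e^{-\Tr XY}\prod_l(Y-z_l)^{-1}_{11}=\mathrm{const}\,\frac{\det[\psi_i(y_j)]}{\Delta(X^\flat)\Delta(y)},\qquad\psi_1=\frac{e^{-X_1y}}q,\quad\psi_i=\frac{e^{-X_1y}Q_i}q.
\]
The constant does not depend on $q$, and $q=1$ is the case without insertion.

For $X_i=x\ne x_a$, repeated integration by parts shows that $\psi_i$ can be taken to be $-(x-x_a)^{-1}$ times
\[
\psi(x;y)=e^{-xy}\sum_{n\ge0}\frac{q^{(n)}(y)}{(x-x_a)^nq(y)}=e^{-xy}\sum_I\frac{|I|!}{(x-x_a)^{|I|}}\prod_{l\in I}\frac1{y-z_l}.
\]
When two entries of $X^\flat$ merge at $x_b$, their rows become $\psi(x_b;y)$ and $(\I\sigma_b)^{-1}(-\partial_x-f_b)\psi(x_b;y)$, up to a factor independent of $q$. The rest of the eigenvalue integrand is antisymmetric, so the determinant may be replaced by the product of its diagonal entries. This gives (ii), and also (i) when $a=0$.

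For $a\ge1$, the two rows at the site $a$ are $e^{-x_ay}/q$ and $e^{-x_ay}Q/q$, where $Q'=q$. Only their antisymmetrized product matters, and
\[
\frac{Q(y_{a1})-Q(y_{a0})}{q(y_{a0})\,q(y_{a1})}=(y_{a1}-y_{a0})\int_0^1du\prod_l\Big(\frac u{y_{a0}-z_l}+\frac{1-u}{y_{a1}-z_l}\Big).
\]
For $q=1$ the right side is $y_{a1}-y_{a0}$. This gives (i). \qed

\end{document}
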